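\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the Benjamin--Lighthill conjecture\\ for rotational water waves of large amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady two-dimensional gravity waves on a unidirectional flow of finite depth with an arbitrary Lipschitz vorticity distribution. The waves are not assumed to be small, periodic or symmetric. In the theory of Benjamin and Lighthill, a steady wave is a train of crests and troughs oscillating about the subcritical stream, and it is determined by its total head $r$ and flow force $s$. This picture is known to be correct for nearcritical $r$. We investigate how much of it survives at large amplitude.

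First, we prove that its geometric part is always true. Every critical point of every wave profile is non-degenerate, and every crest is higher than every trough. Whenever the subcritical stream exists, each crest lies above it and each trough below it. Thus secondary crests do not occur at any amplitude.

Second, we prove that no steady wave of any kind branches off the Stokes waves before the pair $(r,s)$ ceases to be a regular coordinate system for the Stokes waves themselves. Up to that point, they form a connected component of the set of all waves, on which $r$ and $s$ determine the wave.

Third, we show that for some vorticity distributions there are waves beyond the line $r=r_0$ at which the cuspidal region was conjectured to end.
\end{abstract}

\section{Introduction}

This paper is about the set of all steady waves on a two-dimensional flow of an inviscid, incompressible, heavy fluid over a horizontal bottom. The vorticity distribution is prescribed and surface tension is absent. When Bernoulli's constant is close to its critical value, Kozlov, Kuznetsov and Lokharu \cite{KKL17} described the waves of bounded slope completely: there are only Stokes and solitary waves, and the flow force tells them apart. Their proof rests on the smallness of nearcritical waves.

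At large amplitude other waves exist, and little is known about their shape or about the place where they first appear. We address these two questions by methods that require no smallness.

\subsection{Statement of the Problem}

We use the units of \cite{KN,KKL17}, in which the rate of flow and the acceleration due to gravity are equal to one. The water occupies the domain $D=\{x\in\RR,\ 0<y<\eta(x)\}$, and its velocity is $(u,v)=(\psi_y,-\psi_x)$. Given a Lipschitz function $\omega$ on $[0,1]$, we consider the problem
\begin{align}
&\Delta\psi+\omega(\psi)=0 \quad\text{in } D, \label{p1}\\
&\psi(x,0)=0,\quad \psi(x,\eta(x))=1,\quad x\in\RR, \label{p2}\\
&|\nabla\psi(x,\eta(x))|^2+2\eta(x)=3r,\quad x\in\RR, \label{p3}
\end{align}
where $r$ is Bernoulli's constant. The flow is unidirectional:
\begin{equation}\label{p4}
\delta=\inf_D\psi_y>0 .
\end{equation}
A {\it solution} is a pair $(\psi,\eta)$ that satisfies \eqref{p1}--\eqref{p4} and has finite norm in $C^{2,\alpha}(\bar D)\times C^{2,\alpha}(\RR)$. By Schauder's estimates, the choice of $\alpha\in(0,1)$ is immaterial.

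A solution is a {\it wave} if $\eta$ is not constant. Local maxima and minima of $\eta$ are called {\it crests} and {\it troughs}. A {\it Stokes wave} is a wave which, after a translation, is even, has some period $2\Lambda$, and has $\eta$ decreasing on $(0,\Lambda)$. A {\it solitary wave} is, after a translation, even, with $\eta$ decreasing on $(0,\infty)$.

\subsection{Background}

Benjamin and Lighthill \cite{BL} derived a first-order equation for long irrotational waves, whose coefficients are the total head and the flow force $s$. Its bounded solutions oscillate between two roots of a cubic polynomial, which lie on either side of the depth $d_+$ of the subcritical stream. They conjectured that exact waves are likewise determined by $r$ and $s$, and that $(r,s)$ lies in a cuspidal region bounded by the points representing streams. They also expected a third barrier, formed by the highest waves. Cokelet's computations \cite{Cok} place this barrier at waves which are steep but not the highest.

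For nearcritical $r$, the conjecture was verified by Kozlov and Kuznetsov \cite{KK} in the irrotational case and in \cite{KKL17} for flows with vorticity. Away from this regime, three kinds of results are available.

{\it Bounds.} For Stokes waves, the bounds on $s$ and the inequalities $\min\eta<d_+<\max\eta$ go back to Keady and Norbury \cite{KN75,KN} and Benjamin \cite{Ben}. Bounds for arbitrary rotational waves were obtained in \cite{KKL15}. The strongest result is due to Lokharu \cite{L1}, who used the flux function introduced by Kozlov, Lokharu and Wheeler \cite{KLW}. He proved the bounds on $s$, and the inequalities $\inf\eta<d_+<\sup\eta$, whenever the subcritical stream exists. These inequalities concern the extreme heights only. They allow crests below $d_+$, troughs above it, and horizontal inflections at which new crests could be born.

{\it Non-uniqueness.} Plotnikov \cite{Pl} found distinct solitary waves with the same $r$ and $s$. Waves with several crests per period were computed by Chen and Saffman \cite{ChS} and Zufiria \cite{Z}. Subharmonic bifurcations from steep Stokes waves were established by Buffoni, Dancer and Toland \cite{BDT} in deep water, and by Kozlov \cite{K} for rotational flows of finite depth. Baesens and MacKay \cite{BM} explained the computations by a {\it fold} of the Stokes family. For deep water, they located it numerically at steepness $0.402$, which is about nine tenths of the maximal steepness. We know of no theorem which excludes bifurcations before the fold.

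{\it The range of $r$.} For some vorticity distributions, the subcritical stream exists only when $r$ is less than a finite value $r_0$. The rotational conjecture of \cite{KKL17} asserts that there are no waves with $r>r_0$. This is known except when $\omega(0)<0$ and $\int_0^p\omega<0$ for $p\in(0,1]$; see \cite{KKL15,KL}. In the remaining case a weaker bound was obtained in \cite{L2}, and the assertion has been expected to hold as well \cite{KL}.

\section{Main Results}

\subsection{Stream Solutions}

Put
\[
R=\frac{3r}{2},\qquad B(p)=R+\int_p^1\omega(t)\,\D t,\qquad b_0=\min_{[0,1]}B,\qquad m_b(p)=2[B(p)-b].
\]
A {\it stream} is a solution independent of $x$. If its depth is $b$, then its speed on the streamline $\psi=p$ is $\sqrt{m_b(p)}$. Hence the depths of streams are the roots $b<b_0$ of the equation
\[
d(b)=b,\qquad\text{where}\quad d(b)=\int_0^1\frac{\D p}{\sqrt{m_b(p)}} .
\]
We put $d(b)=+\infty$ for $b>b_0$. The function $d$ is strictly convex for $b<b_0$. There are numbers $r_c<r_0\le+\infty$ such that the equation has two roots $d_-<d_+$ exactly when $r\in(r_c,r_0)$; see \cite{KKL17}. They give the supercritical and the subcritical stream respectively. We have $d(b)<b$ between the roots and $d(b)>b$ outside $[d_-,d_+]$.

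If $\omega\le0$ and $\omega(0)<0$, then $r_0$ is finite. It is Bernoulli's constant of the parallel flow whose speed vanishes on the bottom.

\subsection{Flow Force and the Cuspidal Region}

The flow force $s$ of a solution is given by
\begin{equation}\label{ff}
3s=\int_0^{\eta(x)}\left[u^2-v^2+2B(\psi)-2y\right]\D y ,
\end{equation}
and does not depend on $x$. For $b<b_0$ we put
\[
\sigma(b)=\frac13\Big[b^2+2\int_0^1\sqrt{m_b(p)}\,\D p\Big],\qquad\text{so that}\quad \sigma'(b)=\frac23\,[b-d(b)].
\]
The two streams have flow forces $s_\pm=\sigma(d_\pm)$. The cuspidal region is
\[
{\cal C}_\omega=\{(r,s):\ r_c<r<r_0,\ \ s_-\le s<s_+\}.
\]
For $(r,s)\in{\cal C}_\omega$, the set
\[
J(r,s)=\{b\in[d_-,b_0):\ \sigma(b)\ge s\}
\]
is an interval with $d_+$ in its interior.

We use two known facts about solutions with $r\in(r_c,r_0)$.
\begin{itemize}
\item[(F1)] Every wave satisfies $s_-\le s<s_+$, and $s=s_-$ holds exactly for solitary waves \cite{L1}.
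\item[(F2)] The $C^{2,\alpha}$-norms of $\psi$ and $\eta$ are bounded in terms of $\omega$ and $\delta$, locally uniformly in $r$. This follows from \cite[Proposition~4.2]{KKL17} and Schauder's estimates, because $|\eta'|\le\sqrt{3r}/\delta$.
\end{itemize}

\subsection{Definitions and Formulations}

The {\it pressure head}, that is, the pressure plus $y$, is the function
\[
\Pi=B(\psi)-\tfrac12|\nabla\psi|^2 .
\]
It is equal to $\eta$ on the free surface. Our first theorem says that every steady wave is a wave train.

\begin{theorem}\label{T1}
The following assertions are true for every wave.
\begin{itemize}
\item[\sc (I)] If $\eta'(x_0)=0$, then $\eta''(x_0)\neq0$.
\item[\sc (II)] If $x_c$ is a crest, then $\eta(x_c)>\Pi(x,0)$ for all $x\in\RR$. If $x_t$ is a trough, then $\eta(x_t)<\Pi(x,0)$ for all $x\in\RR$.
\end{itemize}
Suppose in addition that $r\in(r_c,r_0)$.
\begin{itemize}
\item[\sc (III)] Every crest lies above the interval $J(r,s)$ and every trough lies below it. In particular, $\eta(x_t)<d_+<\eta(x_c)$.
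\item[\sc (IV)] Unless the wave is solitary, the critical points of $\eta$ form an increasing sequence $(x_k)_{k\in\mathbb Z}$ of alternating crests and troughs. There is a constant $C$, depending on the wave, such that
\[
C^{-1}\le x_{k+1}-x_k\le C\quad\text{and}\quad |\eta''(x_k)|\ge C^{-1}\quad\text{for all } k .
\]
\end{itemize}
\end{theorem}

Thus the profile crosses the level $d_+$ exactly once between a crest and the next trough, and $\sigma-s$ plays for exact waves the part of the cubic in \cite{BL}. By (I), the number of crests per period is constant along any continuous family of periodic waves, including the subharmonic branches of \cite{K}.

To compare waves which need not have a common period, let $h(x,p)$ denote the height of the streamline $\psi=p$. We identify a solution with this function.

\begin{definition}
The {\it distance} between two solutions is the Hausdorff distance between the sets of their horizontal translates, measured in the norm
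\[
\sup_{\RR\times[0,1]}\E^{-|x|}\,(|h|+|\nabla h|).
\]
\end{definition}

Two waves are therefore close when every long piece of either resembles some piece of the other. No control of the phase is required. In particular, the waves arising in a subharmonic, symmetry-breaking or quasi-periodic bifurcation are close to the wave from which they bifurcate.

\begin{definition}
Write a Stokes wave as $H(x,p)=\hat H(x/\Lambda,p)$, where $\hat H$ is even and has period $2$. Linearise the problem with respect to $(\hat H,\Lambda)$ within this class, keeping $r$ and $s$ fixed. The wave is {\it non-degenerate} if the linearised problem has only the trivial solution.
\end{definition}

This is a condition on Stokes waves alone. It says that $(r,s)$ are regular coordinates for them, and it fails at a fold.

\begin{theorem}\label{T2}
Let $r\in(r_c,r_0)$. The small Stokes waves bifurcating from the subcritical stream extend to a unique maximal continuous family $H^s$, $s_*<s<s_+$, of non-degenerate Stokes waves with Bernoulli's constant $r$ and flow force $s$. The following assertions are true.
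\begin{itemize}
\item[\sc (I)] All waves in some neighbourhood of $H^s$ are Stokes waves. Any two of them with the same Bernoulli's constant and flow force differ by a translation.
\item[\sc (II)] The translates of the waves $H^s$ form a connected component of the set of all waves with Bernoulli's constant $r$ and flow force greater than $s_*$.
\item[\sc (III)] Along some sequence $s\to s_*$, one of the following happens:
{\rm (a)} $H^s$ converges to a solitary wave, and $s_*=s_-$;
{\rm (b)} $H^s$ converges to a degenerate Stokes wave;
{\rm (c)} $\min\psi_y\to0$.
\item[\sc (IV)] If $\omega=0$, then {\rm (c)} is impossible. Thus the family never ends at a highest wave.
\end{itemize}
\end{theorem}

Hence the first degeneracy in the class of all steady waves is the first degeneracy in the class of Stokes waves. Two limits of this theorem should be stated. It does not exclude waves in other components, and by \cite{Pl} uniqueness does fail at some points of ${\cal C}_\omega$. Also, in case (b) we prove that uniqueness fails for the linearised problem, but not that the family really turns back, as it does in the computations of \cite{BM}.

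The last theorem disproves the conjectured truncation of the cuspidal region.

\begin{theorem}\label{T3}
There exist a smooth vorticity distribution $\omega\le0$ with $\omega(0)<0$ and a Stokes wave satisfying \eqref{p1}--\eqref{p4} with $r>r_0$.
\end{theorem}

Theorem \ref{T1} is proved in Sections 3 and 4, Theorem \ref{T2} in Sections 5 and 6, and Theorem \ref{T3} in Section 7.

\section{The Pressure Head and Auxiliary Flux Functions}

In this section and the next one, $(\psi,\eta)$ is a fixed wave. We write $z=x+\I y$ and $U=u-\I v=q\E^{-\I\theta}$, where $q\ge\delta$ and $|\theta|<\pi/2$.

We need the theorem of Hartman and Wintner \cite{HW}. Let $w$ be a $C^1$-function in a planar domain whose distributional Laplacian satisfies $|\Delta w|\le C(|\nabla w|+|w|)$. If $w\not\equiv0$ and $w(z_0)=0$, then there is a non-zero homogeneous harmonic polynomial $P$ of some degree $n\ge1$ such that
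\begin{equation}\label{HW}
w(z_0+\zeta)=P(\zeta)+o(|\zeta|^n),\qquad \nabla w(z_0+\zeta)=\nabla P(\zeta)+o(|\zeta|^{n-1}).
\end{equation}
We also need a standard form of the maximum principle.

\begin{lemma}\label{MP}
Let $w\in C^2(O)\cap C(\bar O)$ be a bounded solution of $\Delta w+\beta\cdot\nabla w=0$ in an open set $O\subset D$, where $\beta$ is bounded. If $w\ge k$ on $\partial O$, then $w\ge k$ in $O$. The same is true if $O=D$, $w\in C^1(\bar D)$, $w\ge k$ on the free surface and $w_y=0$ on the bottom.
\end{lemma}

\begin{proof}
Let $V=(2\E^{\lambda R}-\E^{\lambda y})\cosh\kappa x$, where $\lambda=1+\sup|\beta|$. For small $\kappa>0$ we have $\Delta V+\beta\cdot\nabla V<0$. For $t>0$, the function $w+tV$ attains its minimum over $\bar O$, and not at an interior point. In the second case the minimum is not on the bottom either, because $V_y<0$. It remains to let $t\to0$.
\end{proof}

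\subsection{The Pressure Head}

Since $u_x+v_y=0$ and $v_x-u_y=\omega(\psi)$, we have
\begin{equation}\label{CR}
\Pi_x=q^2\theta_y,\qquad \Pi_y=-q^2\theta_x .
\end{equation}
Hence $\operatorname{div}(q^{-2}\nabla\Pi)=0$ and $\operatorname{div}(q^2\nabla\theta)=0$; the second equation is the one used by Hamel and Nadirashvili \cite{HN}. Both functions belong to $C^{1,\alpha}(\bar D)\cap C^2(D)$, and both equations have the form required in Lemma \ref{MP}.

On the bottom $\theta=0$, and so $\Pi_y=0$. Lemma \ref{MP} gives
\begin{equation}\label{range}
\inf\eta\le\Pi\le\sup\eta\le R .
\end{equation}
For $b=\inf\eta$ this means that $q^2\le m_b(\psi)$. Therefore $\eta(x)=\int_0^1u^{-1}\D p\ge d(b)$, whence $b\ge d(b)$. We have recovered the bound of \cite{KKL15}:
\begin{equation}\label{dminus}
\inf\eta\ge d_-\quad\text{when } r\in(r_c,r_0).
\end{equation}
Finally, we differentiate the equality $\Pi=\eta$ along the free surface and use \eqref{CR}. This gives the following condition for the outward normal derivative:
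\begin{equation}\label{robin}
q^2\,\partial_n\theta=\sin\theta\quad\text{on } y=\eta(x).
\end{equation}

\subsection{A Two-Parameter Family of Flux Functions}

We compare the wave with parallel flows that have a constant head $b$ and are inclined to the horizontal at the angle $\pm\arccos a$. Their speed $\sqrt{m_b}$ need not be real at all depths, and so we modify the square root. Fix $\varepsilon\in(0,\delta/3]$ and put
\[
g(m)=\sqrt m\ \ \text{for } m\ge\varepsilon^2,\qquad g(m)=\frac{m+\varepsilon^2}{2\varepsilon}\ \ \text{for } m<\varepsilon^2 .
\]
Let $\chi\ge0$ be a $C^1$-function on $\RR$ which equals $\sqrt m$ for $m\ge\varepsilon^2$. For $b\in\RR$ and $a\in(0,1]$, let
\[
m=m_b(\psi),\qquad c=g(m)-(1-a)\chi(m),\qquad
\Phi_a=\int_0^y\left(u^2-v^2-2cu+m\right)\D y' .
\]
For $a=1$ and $m\ge\varepsilon^2$, this is the flow force flux function of \cite{KLW,L1}. The use of $a<1$ is the new ingredient. We also put
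\begin{equation}\label{K}
K(b)=3s-b^2-2\int_0^1g(m_b)\,\D p,\qquad K_a=K(b)+2(1-a)\int_0^1\chi(m_b)\,\D p .
\end{equation}
Since $u\,\D y=\D\psi$ on vertical lines, we have
\begin{equation}\label{mono}
\Phi_a-K_a=\Phi_1-K(b)-2(1-a)\int_\psi^1\chi(m_b)\,\D p\ \le\ \Phi_1-K(b).
\end{equation}

\begin{lemma}\label{flux}
The function $\Phi_a$ belongs to $C^2(\bar D)$ and is bounded together with its gradient. It satisfies
\begin{align}
&\partial_y\Phi_a+\I\,\partial_x\Phi_a=G,\quad\text{where } G=U^2-2cU+m, \label{G}\\
&\Phi_a(x,0)=0,\qquad \Phi_a(x,\eta(x))=K_a+[\eta(x)-b]^2 . \label{bv}
\end{align}
Moreover, $\Delta\Phi_a+\beta\cdot\nabla\Phi_a=0$ in $D$ with a bounded $\beta$.
\end{lemma}

\begin{proof}
We have $\D m/\D\psi=-2\omega$, and so
\[
\partial_x(u^2-v^2-2cu+m)+\partial_y[2(u-c)v]=2v\,(u_y-v_x+\omega)=0 .
\]
Since $v=0$ on the bottom, $\partial_x\Phi_a=-2(u-c)v$. This proves \eqref{G} and the regularity. Formula \eqref{bv} follows from \eqref{ff}.

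It remains to show that $|\Delta\Phi_a|\le C|G|$. With $c'=\D c/\D\psi$, we find
\[
\Delta\Phi_a=-2\left[c'q^2+\omega\,(2u-c)\right],
\]
which is a bounded function. Where $m\le\varepsilon^2$, we have
\[
\Re\frac GU=u+\frac{mu}{q^2}-2c\ \ge\ \delta+\frac{\min(m,0)}{\delta}-2g(m)\ \ge\ \varepsilon .
\]
Thus $|G|\ge\varepsilon\delta$ there, which suffices.

Where $m>\varepsilon^2$, put $q_0=\sqrt m$, so that $c=aq_0$ and $c'=-a\omega/q_0$. As a polynomial in $U$, $G$ has two roots of modulus $q_0$, and hence $(q-q_0)^2\le|G|$. Furthermore,
\[
\Delta\Phi_a=-\frac{2\omega}{q_0}\left[2uq_0-a(q_0^2+q^2)\right]
=-\frac{2\omega}{q_0}\left[\frac{\Re(G\bar U)}{q}-\Big(a+\frac uq\Big)(q-q_0)^2\right].
\]
The modulus of the last bracket is at most $3|G|$.
\end{proof}

\subsection{Sublevel Sets}

The next lemma uses Rad\'o's argument from the theory of minimal surfaces \cite{Rado}.

\begin{lemma}\label{conn}
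Let $k\le K_a$. If the set $\{z\in D:\Phi_a<k\}$ is not empty, then $k>0$ and the set is connected. Moreover, $\Phi_a$ has no critical point in $\{z\in D:\Phi_a<K_a\}$.
\end{lemma}

\begin{proof}
Let $O$ be a component of the first set. By \eqref{bv}, we have $\Phi_a\ge k$ on $\partial O$, except possibly on the bottom. Lemma \ref{MP} shows that $\partial O$ meets the bottom and that $k>0$. The set then contains a strip $0<y<y_0$, and every component meets this strip. Hence there is only one component.

Let $z_0\in D$ be a critical point with $k=\Phi_a(z_0)<K_a$. The function $\Phi_a$ is not constant by \eqref{bv}, and so \eqref{HW} holds for $\Phi_a-k$ with $n\ge2$. Thus two short segments on which $\Phi_a<k$ issue from $z_0$, and each of the two angles between them contains a segment on which $\Phi_a>k$.

By connectedness, there is a Jordan curve in $\{\Phi_a<k\}\cup\{z_0\}$ which coincides with the first two segments near $z_0$. Its interior lies in $D$ and contains one of the two angles near $z_0$. So $\Phi_a\le k$ on the curve and $\Phi_a>k$ somewhere inside it, contrary to the maximum principle.
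\end{proof}

\begin{proposition}\label{key}
The set $N_b=\{z\in D:\Phi_1<K(b)\}$ is non-empty if and only if $K(b)>0$. In this case, $\Pi-b$ has one and the same strict sign throughout $N_b$ and on the whole bottom.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{conn} and \eqref{bv}.

Suppose that $\Pi(z_0)=b$ for some $z_0\in N_b$. Then $m=q^2>\varepsilon^2$ at $z_0$. Choose $a=\cos\theta(z_0)$. At $z_0$ we have $c=u$, and so $G=U^2-2uU+|U|^2=0$. On the other hand, $\Phi_a(z_0)<K_a$ by \eqref{mono}. This contradicts Lemma \ref{conn}.

Thus $\Pi-b$ has a strict sign on the connected set $N_b$, which contains a strip along the bottom. Since $\Pi_y=0$ on the bottom, Hopf's lemma shows that $\Pi-b$ does not vanish there.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Assertions (I) and (II)}

Let $\eta'(x_0)=0$. Put $b=\eta(x_0)$, $z_0=x_0+\I b$, $\zeta=z-z_0$ and $q_*=q(z_0)$. We claim that
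\begin{equation}\label{theta}
\theta=A\Re\zeta^n+o(|\zeta|^n)\quad\text{for some real } A\neq0 \text{ and some } n\ge1,
\end{equation}
and that this formula may be differentiated once.

To see this, map the part of $D$ near $z_0$ conformally onto a half-neighbourhood of the origin in the lower half-plane. The map $X+\I Y=\zeta+O(|\zeta|^2)$ is of class $C^{2,\alpha}$ up to the free surface. Condition \eqref{robin} becomes $\theta_Y=\rho(X)\theta$ on $Y=0$, where $\rho\in C^1$. The function
\[
\vartheta=\theta\,\exp\Big(-\int_X^{X+Y}\rho(t)\,\D t\Big)
\]
satisfies $|\Delta\vartheta|\le C(|\nabla\vartheta|+|\vartheta|)$, and $\vartheta_Y=0$ on $Y=0$. Its even extension in $Y$ is of class $C^1$ and satisfies the same inequality. It is not identically zero, for otherwise $\theta\equiv0$ in $D$ by \eqref{HW}, and $\eta$ would be constant. Now \eqref{HW} applies with a polynomial that is even in $Y$. This proves \eqref{theta}.

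By \eqref{CR},
\begin{equation}\label{Piexp}
\Pi-b=-q_*^2A\Im\zeta^n+o(|\zeta|^n).
\end{equation}
Since $m-q^2=2(\Pi-b)$, it follows that
\[
U-\sqrt m=q(\E^{-\I\theta}-1)+(q-\sqrt m)=-\I q_*A\zeta^n+o(|\zeta|^n).
\]
For $a=1$ we have $G=(U-\sqrt m)^2$ near $z_0$. Also $\D\Phi_1=\Im(G\,\D z)$ and $\Phi_1(z_0)=K(b)$. Integrating along the ray $\zeta=\varrho\E^{-\I t}$, where $0<t<\pi$, we obtain
\begin{equation}\label{sectors}
\Phi_1-K(b)=\frac{q_*^2A^2}{2n+1}\,\varrho^{2n+1}\sin(2n+1)t+o(\varrho^{2n+1}).
\end{equation}

Suppose that $n\ge2$. Short segments of the rays $(2n+1)t=3\pi/2$ and $(2n+1)t=7\pi/2$ lie in $N_b$, which is connected. So they can be completed to a Jordan curve in $N_b\cup\{z_0\}$. The region above the free surface is outside this curve. Hence the interior of the curve lies in $D$ and contains a short segment of the ray $(2n+1)t=5\pi/2$. On this segment $\Phi_1>K(b)$, contrary to the maximum principle. Therefore $n=1$ and $\eta''(x_0)=A\neq0$, which proves (I).

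By \eqref{sectors} with $n=1$, a short vertical segment below $z_0$ lies in $N_b$. By \eqref{Piexp}, $\Pi-b$ has the sign of $\eta''(x_0)$ on it. Proposition \ref{key} shows that $\Pi-b$ has this sign on the whole bottom, which proves (II).

The same proposition gives
\begin{equation}\label{signs}
K(\eta(x_0))>0\ \text{ if } \eta'(x_0)=0,\qquad K(\Pi(x,0))\le0\ \text{ for all } x\in\RR .
\end{equation}

\subsection{Assertions (III) and (IV)}

Let $b'\in J(r,s)$, and fix $b_1<b_0$ greater than both $b'$ and $d_+$. From \eqref{K},
\[
K'(b)=2[d_\varepsilon(b)-b],\qquad\text{where}\quad d_\varepsilon(b)=\int_0^1\frac{\D p}{\sqrt{\max(m_b,\varepsilon^2)}} .
\]
For small $\varepsilon$ we have $K=3(s-\sigma)$ on $[d_-,b_1]$. On $[b_1,R]$, the continuous functions $d_\varepsilon(b)$ increase to $d(b)>b$ as $\varepsilon\downarrow0$. By compactness, $d_\varepsilon(b)>b$ on this interval for small $\varepsilon$.

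Fix such an $\varepsilon$. Then $K$ decreases on $[d_-,d_+]$ and increases on $[d_+,R]$. Hence $\{b\in[d_-,R]:K(b)\le0\}$ is an interval, and it contains $b'$. By \eqref{range}, \eqref{dminus} and \eqref{signs}, this interval contains $\Pi(0,0)$ and contains no critical value of $\eta$. By (II), crests lie above it and troughs below it. This proves (III).

If the wave is not solitary, then $s_-<s<s_+$ by (F1). Every sequence of its translates has a subsequence converging in $C^2_{\rm loc}$ to a solution with the same $r$ and $s$. A solution with constant $\eta$ has constant $\Pi$ by \eqref{range}. By \eqref{CR} it is a stream, and so its flow force is $s_-$ or $s_+$. Hence all these limits are waves.

If $\eta$ were monotone on arbitrarily long intervals, then some limit would be monotone, and a further limit would be constant, which is impossible. If $\eta''$ tended to zero along a sequence of critical points, then some limit would contradict (I). The lower bound for $x_{k+1}-x_k$ now follows from the uniform continuity of $\eta''$. This proves (IV). \qed

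\section{A Quadratic Form on Half a Wavelength}

In this section and the next one, $r\in(r_c,r_0)$. We cut a wave at its crests and troughs. Conservation of the flow force gives one linear constraint on each cut, and under these constraints the second variation turns out to be non-negative on every piece separately. The model for this argument is the classical fact that non-degenerate minimisers of the Maupertuis action are hyperbolic orbits.

\subsection{Partial Hodograph Transform}

The height function $h$ vanishes for $p=0$ and satisfies (see \cite{CS,KKL17})
\begin{equation}\label{hod}
\Big(\frac{h_x}{h_p}\Big)_x-\Big(\frac{1+h_x^2}{2h_p^2}\Big)_p=\omega(p)\ \ \text{for } 0<p<1,\qquad
\frac{1+h_x^2}{2h_p^2}+h=R\ \ \text{for } p=1 .
\end{equation}
Difference quotients show that $h_x\in C^{2,\alpha}$. Formula \eqref{ff} becomes
\begin{equation}\label{ffh}
3s=\int_0^1\Big[\frac{1-h_x^2}{h_p}+2(B-h)h_p\Big]\D p .
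\end{equation}

Let $H$ be a Stokes wave with a crest at $x=0$ and the next trough at $x=\Lambda$. The linearisation of \eqref{hod} at $H$ is
\begin{equation}\label{lin}
\operatorname{div}({\cal A}\nabla\varphi)=0,\qquad ({\cal A}\nabla\varphi)_2=\varphi\ \text{ for } p=1,\qquad \varphi=0\ \text{ for } p=0,
\end{equation}
with the positive definite matrix
\[
{\cal A}=\begin{pmatrix}H_p^{-1}&-H_xH_p^{-2}\\-H_xH_p^{-2}&(1+H_x^2)H_p^{-3}\end{pmatrix}.
\]
Let ${\cal X}$ be the space of functions in $W^{1,2}((0,\Lambda)\times(0,1))$ that vanish for $p=0$. On this space we define
\[
Q(\varphi,\phi)=\int_0^\Lambda\!\!\int_0^1{\cal A}\nabla\varphi\cdot\nabla\phi\,\D p\,\D x-\int_0^\Lambda(\varphi\phi)|_{p=1}\,\D x,
\]
\[
\ell_j(\varphi)=\int_0^1\frac{H_{xx}\,\varphi}{H_p}\Big|_{x=j\Lambda}\D p,\quad j=0,1,
\]
and we write $Q(\varphi)=Q(\varphi,\varphi)$. By Theorem \ref{T1}, $H_{xx}(j\Lambda,1)\neq0$, and so $\ell_0$ and $\ell_1$ are linearly independent. Let ${\cal X}_0$ be the intersection of their kernels.

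On the lines $x=j\Lambda$ we have $H_x=0$. There the variation of \eqref{ffh} is
\begin{equation}\label{ds}
\int_0^1\Big[-\frac{\varphi_p}{H_p^2}+2B\varphi_p-2(H\varphi)_p\Big]\D p=2\ell_j(\varphi),
\end{equation}
as one sees by integrating by parts and using \eqref{hod}. If $\varphi$ solves \eqref{lin}, then Green's formula gives
\begin{equation}\label{green}
Q(\varphi,\phi)=\bigg[\int_0^1\frac{\varphi_x\phi}{H_p}\,\D p\bigg]_{x=0}^{x=\Lambda}.
\end{equation}
In particular, $Q(H_x,\cdot)=\ell_1-\ell_0$. Thus $H_x$ belongs to ${\cal X}_0$ and lies in the kernel of $Q$ on this space. We put
\[
\nu(H)=\min\{Q(\varphi):\ \varphi\in{\cal X}_0,\ \ \varphi\perp H_x\text{ in } L^2,\ \ \|\varphi\|_{L^2}=1\}.
\]
After the scaling $x=\Lambda\xi$, the form and the three independent constraints depend continuously on $(\hat H,\Lambda)\in C^2\times\RR$. Hence so does $\nu$.

\begin{lemma}\label{nd}
If $\nu(H)>0$, then $H$ is non-degenerate. If $\nu(H)=0$, then $H$ is degenerate.
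\end{lemma}

\begin{proof}
A variation $(\hat\varphi,\lambda)$ of $(\hat H,\Lambda)$ produces the variation
\[
\varphi(x,p)=\hat\varphi(x/\Lambda,p)-\lambda\Lambda^{-1}xH_x(x,p)
\]
of $H$. By \eqref{ds}, it solves the linearised problem with $r$ and $s$ fixed exactly when $\varphi$ satisfies \eqref{lin} and
\begin{equation}\label{ker}
\varphi_x=0\ \text{ at } x=0,\qquad \varphi_x=-\lambda H_{xx}\ \text{ at } x=\Lambda,\qquad \ell_0(\varphi)=0 .
\end{equation}
For such a $\varphi$, formula \eqref{green} gives $Q(\varphi,H_x)=0$, and so $\ell_1(\varphi)=\ell_0(\varphi)=0$. It also gives $Q(\varphi)=-\lambda\ell_1(\varphi)=0$. If $\nu>0$, then $\varphi$ is a multiple of $H_x$, and \eqref{ker} yields $\varphi=0$ and $\lambda=0$.

If $\nu=0$, then $Q\ge0$ on ${\cal X}_0$, and $Q(\varphi)=0$ for some $\varphi\in{\cal X}_0$ which is not a multiple of $H_x$. Hence $Q(\varphi,\cdot)$ is a linear combination of $\ell_0$ and $\ell_1$ on ${\cal X}$. After adding a multiple of $H_x$ to $\varphi$, we have $Q(\varphi,\cdot)=-\lambda\ell_1$ for some $\lambda$. This is the weak form of \eqref{lin}, \eqref{ker}. The corresponding $\hat\varphi$ satisfies homogeneous Neumann conditions on the vertical sides. Its even periodic extension is therefore a weak solution of the linearised problem, and it belongs to $C^{2,\alpha}$ by elliptic regularity. Since $\varphi\neq0$, the wave is degenerate.
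\end{proof}

For even functions of fixed period, the linearisation of \eqref{hod} is a Fredholm operator of index zero in H\"older spaces \cite{CS}. Adding the unknown $\Lambda$ and the equation \eqref{ffh} at $x=0$ preserves the index. So the implicit function theorem applies at a non-degenerate wave $H$. For all $(r',s')$ near $(r,s)$, it gives a locally unique even periodic solution $H^{r',s'}$, which depends smoothly on the parameters. This solution is a Stokes wave, because the critical points of $H(\cdot,1)$ are non-degenerate by Theorem \ref{T1}.

\subsection{Waves of Small Amplitude}

Let $H^+(p)$ be the subcritical stream. The Sturm--Liouville problem
\[
-\big[(H^+_p)^{-3}\phi'\big]'=\mu\,(H^+_p)^{-1}\phi,\qquad \phi(0)=0,\qquad \phi'(1)=[H^+_p(1)]^3\phi(1)
\]
has eigenvalues $\mu_0=-\tau^2<0<\mu_1<\dots$; see \cite{KKL17,KLW}. We normalise the eigenfunctions $\phi_j$ with the weight $1/H_p^+$. For fixed $r$, a smooth curve of Stokes waves bifurcates from $H^+$ at a simple eigenvalue (see \cite{KL}):
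\begin{equation}\label{small}
\hat H=H^++t\,\phi_0(p)\cos\pi\xi+o(t)\ \text{ in } C^{2,\alpha},\qquad \Lambda\to\pi/\tau\quad\text{as } t\downarrow0 .
\end{equation}

\begin{lemma}\label{start}
The waves \eqref{small} have $\nu>0$ for small $t>0$.
\end{lemma}

\begin{proof}
Write $\varphi=\sum a_j(x)\phi_j(p)$. As $t\to0$, the form $Q$ tends to
\[
\sum_j\int_0^{\pi/\tau}\left(a_j'^{\,2}+\mu_ja_j^2\right)\D x .
\]
The constraints $t^{-1}\ell_j(\varphi)=0$ become $a_0(0)=a_0(\pi/\tau)=0$, and $t^{-1}H_x$ tends to $-\tau\phi_0\sin\tau x$. Under these constraints, the limit form is non-negative by Wirtinger's inequality. It vanishes only on the multiples of $\phi_0\sin\tau x$. Hence $\nu$ has a positive limit.
\end{proof}

\subsection{Local Uniqueness among All Waves}

\begin{proposition}\label{iso}
Let $\nu(H)>0$. Then every wave sufficiently close to $H$ is a translate of $H^{r',s'}$, where $r'$ and $s'$ are its Bernoulli's constant and flow force.
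\end{proposition}

\begin{proof}
Suppose that waves $h_n$ tend to $H$ and violate the assertion. Their parameters $(r_n,s_n)$ tend to $(r,s)$. Let $H_n=H^{r_n,s_n}$, and let $\Lambda_n$ be its half-period.

{\it Step 1: cutting the wave.} By (F2), the $h_n$ are bounded in $C^{2,\alpha}$. Hence on intervals of any fixed length they are uniformly $C^2$-close to translates of $H$. For large $n$, the critical points of $h_n(\cdot,1)$ therefore form a sequence $(x_k)_{k\in\mathbb Z}$, with crests at even $k$, and
\[
\epsilon_k=x_{k+1}-x_k-\Lambda_n
\]
tends to zero uniformly in $k$ as $n\to\infty$. Put
\[
w_k(x,p)=h_n(x_k+x,p)-H_n(k\Lambda_n+x,p),\qquad \gamma_n=\sup_k\max_{|x|\le2\Lambda}|w_k| .
\]
Then $0<\gamma_n\to0$ and $\partial_xw_k(0,1)=0$. Omitting the variable $p$, we have
\begin{equation}\label{shift}
w_{k+1}(x)=w_k(\Lambda_n+\epsilon_k+x)+H_n((k+1)\Lambda_n+\epsilon_k+x)-H_n((k+1)\Lambda_n+x).
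\end{equation}

Each $w_k$ is the difference of two solutions of \eqref{hod} with the same $R$. So it solves a problem of the form \eqref{lin}, with a matrix that is bounded in $C^{1,\alpha}$ and converges to ${\cal A}(k\Lambda+\cdot)$. By Schauder's estimates, $w_k=O(\gamma_n)$ in $C^{2,\alpha}$ for $|x|\le3\Lambda/2$.

Differentiate \eqref{shift} at $(x,p)=(0,1)$. Since $H_{xx}(j\Lambda,1)\neq0$, we get $\epsilon_k=O(\gamma_n)$. Now \eqref{shift} extends the $C^{2,\alpha}$-estimate to $|x|\le2\Lambda$. All these bounds are uniform in $k$.

{\it Step 2: passing to the limit.} Renumber the $x_k$ by an even shift so that $\max|w_k|\ge\gamma_n/2$ for $k=0$ or $k=1$. Along a subsequence, $w_k/\gamma_n\to\varphi_k$ in $C^2$ for $|x|\le2\Lambda$, and $\epsilon_k/\gamma_n\to e_k$, for every $k$. The functions $\varphi_k$ are uniformly bounded in $C^{2,\alpha}$, and not all of them vanish. They solve \eqref{lin} for the wave $H(k\Lambda+\cdot)$, and
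\begin{equation}\label{chain}
\varphi_{k+1}(x)=\varphi_k(\Lambda+x)+e_kH_x((k+1)\Lambda+x),\qquad \partial_x\varphi_k(0,1)=0 .
\end{equation}
The waves $h_n$ and $H_n$ have the same flow force. Hence \eqref{ds} gives
\begin{equation}\label{con}
\int_0^1\frac{H_{xx}(k\Lambda,p)}{H_p(k\Lambda,p)}\,\varphi_k(0,p)\,\D p=0\quad\text{for all } k .
\end{equation}
By \eqref{chain}, $\varphi_k(\Lambda,\cdot)=\varphi_{k+1}(0,\cdot)$. Therefore the restriction of $\varphi_k$ to $0<x<\Lambda$ belongs to ${\cal X}_0$. Here and below, for odd $k$ this restriction is first reflected in the line $x=\Lambda/2$.

{\it Step 3: a monotone quantity.} Put
\[
E_k=\int_0^1\frac{\varphi_k(0,p)\,\partial_x\varphi_k(0,p)}{H_p(k\Lambda,p)}\,\D p .
\]
We apply \eqref{green} and \eqref{chain}. The term containing $e_k$ vanishes by \eqref{con}, and so
\[
E_{k+1}-E_k=Q(\varphi_k)\ge0 .
\]
Since $E_k$ is bounded, $Q(\varphi_k)\to0$ as $|k|\to\infty$. Along a sequence of even $k\to+\infty$, the functions $\varphi_k$ converge in $C^2$ to an element of ${\cal X}_0$ on which $Q$ vanishes. This element is a multiple of $H_x$, and so it vanishes at $x=0$. Hence $E_k\to0$ along this sequence. The same is true for $k\to-\infty$.

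By monotonicity, $E_k=0$ and $Q(\varphi_k)=0$ for all $k$. Thus each $\varphi_k$ is a multiple of $H_x(k\Lambda+\cdot)$ for $0\le x\le\Lambda$. The second relation in \eqref{chain} shows that this multiple is zero. The first one then gives $e_k=0$ and $\varphi_k=0$ for $|x|\le2\Lambda$, for all $k$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\subsection{Assertions (I)--(III)}

By Lemmas \ref{start} and \ref{nd}, the waves \eqref{small} are non-degenerate for small $t>0$. Hence $\D s/\D t\neq0$, and by (F1) they are parametrised by $s$ in a left neighbourhood of $s_+$. The implicit function theorem gives the unique maximal family $H^s$, and $s_*\ge s_-$ by (F1).

The function $\nu(H^s)$ is continuous and positive near $s_+$. By Lemma \ref{nd} it has no zeros, and so it is positive on $(s_*,s_+)$. Now (I) follows from Proposition~\ref{iso}.

The translates of the waves $H^s$ form a connected subset of the set described in (II). This subset is open by Proposition \ref{iso}. If $H^{s_n}$ tends to a wave $h$ with flow force $s>s_*$, then $s_n\to s$, and $s<s_+$ by (F1). So $h$ is at distance zero from $H^s$, that is, it is a translate of $H^s$. Thus the subset is also closed, which proves (II).

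Suppose that (c) does not happen. By (F2), along a sequence $s\downarrow s_*$ the waves $H^s$ converge locally in $C^{2,\alpha}$ to a solution with flow force $s_*$, and the half-periods tend to some $\Lambda\in[0,\infty]$. By Theorem \ref{T1}, the limit has $\eta(0)\ge d_+$. Since $s_*<s_+$, it is not a stream, and in particular $\Lambda>0$.

If $\Lambda=\infty$, then the limit is a solitary wave, and $s_*=s_-$ by (F1). If $\Lambda<\infty$, then it is a Stokes wave. It is degenerate, for otherwise the family could be continued beyond $s_*$. This proves (III).

\subsection{The Irrotational Case}

Let $\omega=0$. We use the idea, due to Plotnikov \cite{Pl}, that the second variation acquires many negative directions near stagnation. Let $q_c$ be the speed at the crest of $H^s$.

The pressure $P=R-y-q^2/2$ is superharmonic, vanishes on the free surface, and has $P_y=-1$ on the bottom. Hence $P\ge0$. Euler's equation $uu_x+vu_y=-P_x$ then shows that $u$ is non-decreasing along the surface from crest to trough. Since $u$ is harmonic and $u_y=0$ on the bottom, $u\ge q_c$ in $D$. So it suffices to bound $q_c$ from below.

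For $0<x\le\Lambda$, consider the contour formed by the surface over $(0,x)$, the horizontal segment at height $\eta(x)$, and a segment of the crest line. The circulation around it is zero, and $q^2\le2(R-y)$. Therefore
\[
\int_{\eta(x)}^{\eta(0)}\sqrt{2(R-y)}\,\D y\le x\sqrt{2[R-\eta(x)]} .
\]
It follows that
\begin{equation}\label{drop}
\eta(0)-\eta(x)\le 3x/2,\qquad q^2(x,\eta(x))\le q_c^2+3x .
\end{equation}
Since $1\le R\max q$, and $q$ is greatest at the trough by \eqref{range}, we have $3\Lambda\ge R^{-2}-q_c^2$. Thus $\Lambda$ is bounded from below when $q_c$ is small.

In the variables $(x,y)$, the form is
\[
Q(\varphi)=\iint u^2|\nabla\varphi|^2\,\D x\,\D y-\int_{y=\eta}\varphi^2\,\D x .
\]
Take $\varphi=w/u$, where $w$ vanishes near the bottom and near the line $x=\Lambda$. Then $u^2|\nabla\varphi|^2=|\nabla w|^2-\operatorname{div}(w^2u^{-1}\nabla u)$. We have $u_x=0$ on the crest line. On the surface, $\partial_nu$ equals the tangential derivative of $v$, and $q\,\D q=-\tan\theta\,\D x$. Hence
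\begin{equation}\label{Qw}
Q(w/u)=\iint|\nabla w|^2\,\D x\,\D y-\int_{y=\eta}w^2\Big(\D\theta+\frac{\D x}{q^2}\Big).
\end{equation}

Let $\varrho$ be the distance from the crest. It increases along the surface, where $x\le\varrho\le2x$ by \eqref{drop}. Fix $f\in C_0^\infty(0,1)$ equal to one on $[1/3,2/3]$, and put
\[
w_j=f\big(j+1+T^{-1}\log\varrho\big),\qquad j=1,2,3 .
\]
Suppose that $T$ is large and $q_c^2\le\E^{-4T}$. Then the $w_j$ are admissible in \eqref{Qw} and have disjoint supports. With an absolute constant $C$,
\[
\iint|\nabla w_j|^2\,\D x\,\D y\le\frac CT,\qquad \Big|\int w_j^2\,\D\theta\Big|\le C,\qquad \int\frac{w_j^2}{q^2}\,\D x\ge\frac15\Big(\frac T3-\log2\Big).
\]
The second bound follows by integration by parts, because $|\theta|<\pi/2$. The third holds because $q^2\le5x$ on the relevant part of the surface.

For large $T$, the form $Q$ is therefore negative definite on a three-dimensional space. Such a space meets ${\cal X}_0$ non-trivially, contrary to $\nu(H^s)>0$. Thus $q_c^2>\E^{-4T}$ for a constant $T$ depending only on $r$. This proves (IV). \qed

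\section{Proof of Theorem \ref{T3}}

We join a deep-water Stokes wave to an almost stagnant bottom layer by means of a thick irrotational layer. The wave hardly disturbs the bottom layer, but its mass transport changes the relation between depth and flux.

Gravity is equal to one, and the flux will be normalised at the end. All functions are even and $2\pi$-periodic in $x$. Angle brackets denote the mean in $x$, and $|\partial|$ is the operator that multiplies $\cos kx$ by $k$. Stream functions are taken in $C^{2,\alpha}$. The data $f_1$ and $f_2$ below belong to $C^{1,\alpha}$ and have zero mean.

{\it The upper layer.} The classical deep-water Stokes waves bifurcate from a simple eigenvalue, and their speed satisfies $c^2=1+t^2+O(t^4)$, where $t$ is the amplitude. By \cite{CR}, the problem linearised at fixed speed is therefore invertible for small $t\neq0$. Fix such a wave, with speed $c_0$, and normalise it so that
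\begin{equation}\label{deep}
\psi=0\quad\text{and}\quad|\nabla\psi|^2+2\eta=c_0^2\quad\text{on } y=\eta(x).
\end{equation}
Then $\psi=c_0y+I+O(\E^y)$ as $y\to-\infty$, for some constant $I$.

We have $I>0$. Indeed, the first equation in \eqref{hod} shows that $\langle q^2\rangle=c_0^2$ on every streamline. Hence $\langle\eta\rangle=0$, and $\langle h_p\rangle=\langle1/u\rangle>1/c_0$ by Jensen's inequality. Therefore $I=\int_{-\infty}^0(c_0\langle h_p\rangle-1)\,\D p>0$.

Consider harmonic functions in $-1<y<\eta(x)$ which satisfy \eqref{deep} and
\[
(\partial_y-|\partial|)\psi=c+f_1\quad\text{at } y=-1 .
\]
For $f_1=0$, this is equivalent to the deep-water problem with speed $c$. By the implicit function theorem, there is a solution near the fixed wave which depends smoothly on $(c,f_1)$ near $(c_0,0)$. Let $g_1(c,f_1)$ be the mean-free part of $(\partial_y+|\partial|)\psi$ at $y=-1$.

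{\it The lower layer.} Take a smooth $\omega\le0$ on $\RR$ such that $\omega(0)<0$, $\omega=0$ on $[1,\infty)$ and $2\int_0^1\omega=-c_0^2$. Let
\[
\Psi''+\omega(\Psi)=0,\qquad \Psi(0)=\Psi'(0)=0 .
\]
Then $\Psi'>0$ for $y>0$, and $\Psi'=c_0$ where $\Psi\ge1$. Fix $L>0$ with $\Psi(L)>1$. In the strip $0<y<L$, consider equation \eqref{p1} with the conditions
\[
\psi(x,0)=0,\qquad\langle\psi_y(\cdot,0)\rangle=\lambda,\qquad (\partial_y+|\partial|)\psi-\langle\psi_y\rangle=f_2\ \text{ at } y=L .
\]
The linearisation at $\Psi$ is elliptic and splits into Fourier modes. The zero mode is a Cauchy problem for an ordinary differential equation. For $k\ge1$, the homogeneous problem is
\[
-\phi''+[k^2-\omega'(\Psi)]\phi=0,\qquad\phi(0)=0,\qquad\phi'(L)+k\phi(L)=0 .
\]
For $k=0$ this last problem has the positive solution $\Psi'$, and so its lowest eigenvalue is zero. Hence it is coercive for $k\ge1$, and the linearisation is invertible.

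We obtain a solution depending smoothly on small $(\lambda,f_2)$. For $f_2=0$ it is the parallel flow with bottom speed $\lambda$. Let $c(\lambda,f_2)=\langle\psi_y(\cdot,L)\rangle$, and let $g_2(\lambda,f_2)$ be the mean-free part of $(\partial_y-|\partial|)\psi$ at $y=L$.

{\it Joining the layers.} For large $T$, put $\lambda=1/T$ and $c=c(\lambda,f_2)$. By the contraction principle, the system
\[
f_1=\E^{-T|\partial|}g_2(\lambda,f_2),\qquad f_2=\E^{-T|\partial|}g_1(c,f_1)
\]
has a solution with $f_1,f_2=O(\E^{-T})$. Raise the upper layer by $Y=L+T+1$. In the gap $L<y<L+T$, put
\[
\psi=\langle\psi(\cdot,L)\rangle+c\,(y-L)+\tfrac12|\partial|^{-1}\big[\E^{(y-L-T)|\partial|}g_1-\E^{(L-y)|\partial|}g_2\big].
\]
This function is harmonic. Its Cauchy data agree with those of both layers, once a constant $F$ is added to the upper stream function.

The resulting flow is unidirectional for large $T$. In the lower layer $\psi_y\ge\lambda-O(\E^{-T})>0$, and above it the velocity is uniformly close to that of the deep-water wave. In particular $\psi>1$ above the lower layer, and so \eqref{p1} holds everywhere. We have constructed a Stokes wave with flux $F$ and head $R=Y+c_0^2/2$.

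Since $c=(c_0^2+T^{-2})^{1/2}+O(\E^{-T})$, we have
\[
F=\Psi(L)+c_0T+(c_0-I)+o(1)=\Psi(Y)-I+o(1)\quad\text{as } T\to\infty .
\]
The parallel flow with flux $F$ and zero bottom speed has depth $d_0$ given by $\Psi(d_0)=F$, and head $R_0=d_0+c_0^2/2$. Therefore
\[
R-R_0=Y-d_0=I/c_0+o(1)>0
\]
for large $T$. Scaling the flux to one, we obtain $r>r_0$. \qed

\end{document}
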